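# Three-dimensional steady water waves with vorticity: pure gravity waves and bifurcation from shear flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct doubly periodic, truly three-dimensional travelling water waves with vorticity and without surface tension, in finite and infinite depth. They form real-analytic branches, with no amplitudes removed, and exist for an open dense set of rectangular period lattices. They include waves on non-uniform currents and waves in which every particle path is closed. With surface tension, we show that truly three-dimensional waves bifurcate from a large class of shear flows $U(x_3)$ whose vorticity need not be small. This disproves a conjecture of Seth, Varholm, Wahlén and Weber.

## 1. Introduction

A steady water wave solves
$$
(\mathbf u\cdot\nabla)\mathbf u+\nabla p+g\mathbf e_3=0,\qquad \nabla\cdot\mathbf u=0\qquad\text{in }-d<x_3<\eta(x_1,x_2). \tag{1.1}
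$$
The velocity is tangent to the boundary, and $p=\sigma\mathcal K$ on the surface. Here $\sigma\ge0$ is the surface tension and $\mathcal K=-\nabla\cdot(\nabla\eta/\sqrt{1+|\nabla\eta|^2})$. If $d=\infty$, the velocity tends to a constant as $x_3\to-\infty$, and $\tanh(Kd)$ below means $1$. A wave is *symmetric* if $\eta\circ R_j=\eta$ and $\mathbf u\circ R_j=(-1)^jR_j\mathbf u$ for $j=1,2$, where $R_j$ reflects the $j$th coordinate.

### 1.1 Previous results

**With surface tension.** Irrotational doubly periodic waves are constructed in [RS, CN, BBM]. Two rotational classes are known:

- Waves on Beltrami flows [LSW], recently continued globally in [HTW].
- The symmetric waves of Seth, Varholm and Wahlén [SVW], based on an ansatz of Lortz [L]. They bifurcate from uniform flow, and their vorticity is of the order of the amplitude squared.

Seth, Varholm, Wahlén and Weber [SVWW] asked whether symmetric waves bifurcate from other shear flows. They proved that a $C^2$ curve of symmetric waves issuing from a non-constant, non-vanishing flow $U(x_3)\mathbf e_1$ is two-dimensional to leading order. In the remark after their main theorem, they conjectured that truly three-dimensional waves do not appear at higher order either.

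**Without surface tension.** The problem now has small divisors. Iooss and Plotnikov [IP1, IP2] constructed irrotational waves in deep water for Cantor sets of parameters. Alazard and Métivier [AM] proved that the symmetric ones are smooth, and left analyticity open. See [FMT] for quasi-periodic irrotational waves.

Earlier, Plotnikov [P] obtained irrotational waves in finite depth by fixing a parameter at a rational value, which removes the small divisors. I know that work through [IP1, §1.1], and I claim no novelty for the existence of irrotational waves. With vorticity, to my knowledge, only formal power series were available [GNPW].

### 1.2 Pure gravity waves

Scale the $x_1$-period to $2\pi$, and let $\varepsilon$ be an amplitude parameter. To each periodic streamline we attach two numbers. The first is the mean particle speed $\omega$ in the direction $\mathbf e_1$. The second is the time average $\varepsilon^2E$ of $|\mathbf u/\omega-\mathbf e_1|^2$. We prescribe the vorticity through a law
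$$\omega=f(E). \tag{1.2}$$

For $\kappa>0$, $d\in(0,\infty]$ and $k\in\mathbb Z^2$, put
$$
K=\sqrt{k_1^2+\kappa^2k_2^2},\qquad K_*=\sqrt{1+\kappa^2},\qquad g_0=\frac1{K_*\tanh (K_*d)},
$$
$$
\nu=\kappa g_0,\qquad \mathcal D(k)=g_0K\tanh(Kd)-k_1^2 .
$$
Call $(\kappa,d)$ **admissible** if:

- **(A1)** $\nu$ is rational, with denominator $q$, and $qg_0^2/2\notin\mathbb Z$;
- **(A2)** $\mathcal D(k)\neq0$ for $k_1\ge1$, $k_2\ge0$, $k\ne(1,1)$;
- **(A3)** $\partial\nu/\partial\kappa\ne0$.

Admissible pairs are dense, both in finite and in infinite depth (Lemma 4.1). An example is $\kappa=3/4$, $d=\infty$.

**Theorem 1.** *Let $\sigma=0$ and let $(\kappa,d)$ be admissible. There are $E_*,\delta>0$ with the following property. Let $|\varepsilon|<\delta$, and let $f$ be holomorphic on $\{|E|<E_*\}$, real for real $E$, with $\|f-1\|_\infty<\delta$. Then, for suitable $g$ and $\ell$, there is a symmetric real-analytic wave with periods $2\pi$ and $2\pi\ell$ satisfying (1.2). The wave, $g$ and $\ell$ depend analytically on $(\varepsilon,f)$, and*
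$$
(\eta/\varepsilon,\ g,\ \ell)=\big(\cos x_1\cos(x_2/\ell),\ g_0,\ 1/\kappa\big)+O(|\varepsilon|+\|f-1\|_\infty).
$$
*The wave is rotational unless $(1+\varepsilon^2E)f(E)$ is constant in $E$.*

Varying $g$ is equivalent, by scaling, to varying the wave speed. Any analytic family $f=f_\varepsilon$ gives a branch whose Stokes expansion in $\varepsilon$ converges. Four choices are of particular interest.

- **(a)** The law $f=(1+\varepsilon^2E)^{-1}$ gives analytic branches of analytic irrotational waves, including in deep water.
- **(b)** Let $h$ be real-analytic near $2\pi$, with $1+2\pi h'(2\pi)\neq0$. A suitable $f_\varepsilon$ gives waves whose Bernoulli function is $h(2\pi/\omega)$ plus a constant. This is the class of [SVW], now without surface tension and without smallness of $h$.
- **(c)** The law $f=1$ gives waves in which, in a suitable frame, every particle path is closed, as in Gerstner's planar wave.
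- **(d)** A fixed non-constant $f$ gives a branch that is three-dimensional at leading order and bifurcates from a non-uniform current $U(x_2,x_3)\mathbf e_1$. The current is determined together with the wave.

The periods can also be held fixed.

**Theorem 2.** *Let $\sigma=0$, $g>0$ and $d\in(0,\infty]$. For an open dense set of $(\lambda_1,\lambda_2)\in(0,\infty)^2$ there is an analytic curve of symmetric analytic waves with periods $\lambda_1,\lambda_2$. The surface is flat at $\varepsilon=0$. For $\varepsilon\neq0$ the waves are rotational, and they are three-dimensional at leading order.*

### 1.3 Waves on vertically sheared currents

Let $\sigma>0$ and $d<\infty$. Suppose that $U>0$ on $[-d,0]$ and $g\int_{-d}^0U^{-2}<1$. Then linear planar waves on $U$ have a unique wave number $k_0>0$, the root of
$$
g+\sigma k^2=\min\Big\{\int_{-d}^0U^2(\varphi'^2+k^2\varphi^2):\ \varphi(-d)=0,\ \varphi(0)=1\Big\}.
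$$

**Theorem 3.** *Let $g,\sigma>0$ and $d<\infty$. Let $V$ be any real-analytic function of $(x_3+d)^2$ on $-d\le x_3\le0$, and put $U=c+V$. The conditions*
$$
U>0,\qquad g\int_{-d}^0U^{-2}<1,\qquad |U'|\le\tfrac12k_0U\tanh\big(k_0(x_3+d)\big) \tag{1.3}
$$
*hold for all large $c$. Suppose they hold for $c=c_*$. Then, for all but finitely many $c\ge c_*$, an analytic curve of symmetric analytic waves with fixed periods bifurcates from $U(x_3)\mathbf e_1$, and*
$$
\eta=\varepsilon\cos k_0x_1+\varepsilon^2\Big(\eta_2(x_1)+\cos\frac{k_0x_1}2\,\cos\kappa x_2\Big)+O(\varepsilon^3)
$$
*for some $\kappa>0$ and some function $\eta_2$.*

This agrees with the theorem of [SVWW] and disproves their conjecture. Away from the bed, (1.3) allows vorticity up to about half the intrinsic wave frequency $k_0U$. All three theorems concern waves of small amplitude.

### 1.4 Method

We use Lagrangian coordinates. The law (1.2) is a rescaled form of Lortz' ansatz that remains regular on shear flows.

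For $\sigma=0$ we add an equation forcing the linearised surface operator to have principal part proportional to $\partial_x^2+\nu|D_y|$, with the same rational $\nu$ for every solution. The use of rationality is due to Plotnikov, and the normal form follows [IP1, AM]. The main estimate, Lemma 5.1, shows that the normal form survives vorticity. We conclude by Newton's method with an approximate inverse, as in Zehnder [Z]. The proofs do not rely on results from the cited papers.

## 2. Lagrangian formulation

Let $I=[-d,0]$, or $(-\infty,0]$ in deep water, where conditions at $z=-d$ are omitted. The labels are $(x,y,z)\in\mathbb T^2\times I$, with $\mathbb T=\mathbb R/2\pi\mathbb Z$. From now on, derivatives refer to the labels.

Write $\langle\cdot\rangle$ for the $x$-mean, $\Pi=1-\langle\cdot\rangle$, and $\partial_x^{-1}$ for the mean-zero primitive. The formulas of this section extend to complex values with $|v|^2=v\cdot v$.

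We seek the position map in the form
$$
X=(a,\ell b,\tau z)+\varepsilon Y,\qquad a=x+\alpha(x,y),\quad b=y+\beta(y),
$$
together with a scalar $\phi$. The constant $\tau$ is near $1$ and is needed only for Theorem 2. We always impose the following conditions:

- $Y\circ R_j=R_jY$, and $Y_3=0$ at $z=-d$;
- $\alpha$ and $\phi$ are odd in $x$ and even in $y$, and $\beta$ is odd.

With $\Phi'=f^2/2$, define
$$
T=a_x^{-1}\partial_x,\quad M=DX,\quad J=\frac{\kappa\det M}{a_x},\quad E=\langle a_x|TY|^2\rangle,\quad \omega=f(E),\quad u=\omega TX,
$$
$$
\Gamma=\omega(1+\varepsilon^2E),\qquad H=\tfrac12\omega\Gamma+\varepsilon^2\Phi(E),\qquad p=H-\tfrac12|u|^2-gX_3 .
$$
Then $\nabla H=\omega\nabla\Gamma$. Our equations are $\mathcal F_1=\mathcal F_2=\mathcal F_3=0$, where
$$
\varepsilon\mathcal F_1=M^Tu-\Gamma\nabla a-\varepsilon\nabla\phi,\qquad
\varepsilon\mathcal F_2=\partial_xJ,\qquad
\varepsilon\mathcal F_3=(\sigma\mathcal K-p)|_{z=0},
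$$
and $\mathcal K$ is the curvature of the surface $X|_{z=0}$. Each right-hand side vanishes at $\varepsilon=0$, so the $\mathcal F_i$ are analytic there. Explicitly,
$$
\mathcal F_1=\omega\Xi-\nabla\phi,\qquad \Xi=\nabla Y_1+M^TTY-\varepsilon E\nabla a,
$$
$$
\mathcal F_3=\frac{\omega^2}{2a_x}\Xi_1+gY_3-\varepsilon\Phi(E)+\frac\sigma\varepsilon\mathcal K .
$$
The function $\Xi_1=2\partial_xY_1+\varepsilon a_x(|TY|^2-E)$ has zero $x$-mean, and $\Xi_2,\Xi_3$ are odd in $x$. Hence $\langle\mathcal F_1\rangle=0$ identically.

Applying $F\mapsto(\omega/a_x)(\partial_xF-\nabla F_1)$ to the definition of $\mathcal F_1$ gives
$$
\mathfrak t:=M^T(\omega Tu+g\mathbf e_3)=-\nabla p+\frac{\varepsilon\omega}{a_x}\big(\partial_x\mathcal F_1-\nabla\mathcal F_{1,1}\big). \tag{2.1}
$$

**Real solutions are waves.** Suppose that $\mathcal F_1=\mathcal F_2=\mathcal F_3=0$ and that $M$ is uniformly close to $\operatorname{diag}(1,1/\kappa,1)$. Then $X$ is a diffeomorphism from $\mathbb R^2\times I$ onto a region $-\tau d\le x_3\le\eta$.

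The field $\mathbf u=u\circ X^{-1}$ is symmetric and tangent to the boundary. Its divergence is $(\det M)^{-1}\partial_x(\omega J/\kappa)=0$. Identity (2.1) is Euler's equation, and $\mathcal F_3=0$ is the pressure condition.

Particles move with $da/dt=\omega$, so $\omega$ and $E$ have the meaning given in §1.2. The vorticity two-form is $d\Gamma\wedge da$. It vanishes identically exactly when $\Gamma$ is constant.

### Linearisation

Vary only $(Y,\phi)$, and introduce the good unknowns $(\zeta,\psi)$ by
$$\dot Y=J^{-1}M\zeta,\qquad \dot\phi=\psi+u\cdot\dot Y .$$
The bottom condition becomes $\zeta_3=0$. Put
$$
S=\frac{\omega M^TM}{a_xJ},\qquad P=\omega M^TT(J^{-1}M)-J^{-1}(Du)^TM,\qquad n=\frac{\nabla a_x}{a_x},
$$
$$
r=f'(E)\Xi-\varepsilon\omega\nabla a,\qquad s=-2J^{-1}M^T\partial_xTY .
$$
Integration by parts gives $\dot E=\langle s\cdot\zeta\rangle$, and
$$
\begin{aligned}
\dot{\mathcal F}_1&=S\zeta_x+P\zeta+r\langle s\cdot\zeta\rangle-\nabla\psi,\\
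\dot{\mathcal F}_2&=\partial_x(\operatorname{div}\zeta+n\cdot\zeta),\\
\dot{\mathcal F}_3-\frac\omega{a_x}\dot{\mathcal F}_{1,1}&=\omega T\psi+J^{-1}\mathfrak t\cdot\zeta+\sigma D\mathcal K[X]\dot Y .
\end{aligned} \tag{2.2}
$$
The first line is a rewriting of
$$\dot{\mathcal F}_1=\omega M^TT\dot Y-(Du)^T\dot Y+r\dot E-\nabla\psi.$$
The second follows from Piola's identity. For the third, compute
$$\dot{\mathcal F}_3=\omega u\cdot T\dot Y+g\dot Y_3+\frac{\omega}{a_x}r_1\dot E+\sigma D\mathcal K[X]\dot Y$$
and subtract. The terms containing $\dot E$ cancel.

### Linear waves

Take $\varepsilon=0$, $\alpha=\beta=0$, $\tau=1$, and replace $\omega$ by a given function $U(z)$. For $k_1\ne0$ and $K^2=k_1^2+k_2^2/\ell^2$, let $Z_K$ solve
$$(U^{-2}Z')'=K^2U^{-2}Z,\qquad Z'(-d)=0,\quad Z'(0)=U(0)^2.$$
In deep water we use only $U=1$ and $Z_K=e^{Kz}/K$. With $\Theta=Z_K\cos k_1x\cos k_2y$, set
$$
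Y=U^{-2}(\Theta_x,\Theta_y/\ell,\Theta_z),\qquad\phi=2\Theta_x/U. \tag{2.3}
$$
Substitution gives $\mathcal F_1=\mathcal F_2=0$, $Y_3|_{z=0}=\cos k_1x\cos k_2y$, and
$$
\mathcal F_3=\mathsf m(k)\,Y_3|_{z=0},\qquad \mathsf m(k)=g+\sigma K^2-k_1^2\,\mathsf n(K),\qquad \mathsf n(K)=Z_K(0). \tag{2.4}
$$
For $U=1$ we have $\mathsf n(K)=1/(K\tanh Kd)$.

## 3. Analytic tools

Let $e_k=e^{i(k_1x+k_2y)}$ and $|k|=|k_1|+|k_2|$. Fix a large constant $\Lambda$. For $0<\rho\le1$ put
$$\rho(z)=\rho-\Lambda\operatorname{dist}(z,I),\qquad D_\rho=\{z\in\mathbb C:\rho(z)>0\}.$$
Let $\mathcal A_\rho$ consist of the series $v=\sum v_k(z)e_k$ with $v_k$ holomorphic on $D_\rho$ and
$$
\|v\|_\rho=\sum_k\sup_{z\in D_\rho}e^{\rho(z)|k|}|v_k(z)|<\infty .
$$
Let $\mathcal A_{\rho,j}$ have the norm $\|v\|_{\rho,j}=\sum_{|\gamma|\le j}\|\partial^\gamma v\|_\rho/\gamma!$.

These are Banach algebras of analytic functions. The traces at $z=0,-d$ and the operators $\Pi$, $\partial_x^{-1}$ have norm at most one. Cauchy's estimate gives $\|\nabla v\|_{\rho'}\le C(\rho-\rho')^{-1}\|v\|_\rho$. Constants $C$ never depend on $\rho$ or $k$.

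Since $\rho(\vartheta z)\ge\rho(z)$ for $0\le\vartheta\le1$, we have
$$\|(v-v|_{z=0})/z\|_\rho\le\|v_z\|_\rho. \tag{3.1}$$
If $\lambda=\lambda(x,y)$ satisfies $\|\lambda/K-1\|_\rho\le1/8$, then
$$\|(Kz)^je^{z\lambda}e_k\|_\rho\le C_je^{\rho|k|}. \tag{3.2}$$
To prove (3.2), expand $e^{z\lambda}=e^{Kz}\sum_l(Kz)^l(\lambda/K-1)^l/l!$. Then use $|Kz|^{j+l}/l!\le C_j4^le^{K|z|/2}$ and
$$K(\operatorname{Re}z+|z|/2)\le\tfrac32K\operatorname{dist}(z,I)\le\Lambda|k|\operatorname{dist}(z,I).$$

### The interior problem

Put $S^0=\operatorname{diag}(1,\kappa^{-2},1)$.

**Lemma 3.1.** *Let $\mathcal S$ act on the mode $k$ by a matrix $S_k(z)$. Suppose that only finitely many different matrices occur, each holomorphic near $I$ and Hermitian positive definite on $I$. If $d=\infty$, suppose $S_k=S^0$. For large $\Lambda$ and data of zero $x$-mean, consider*
$$\mathcal Sv-\nabla\psi=F,\qquad\operatorname{div}(v-G)=0,\qquad v_3|_{z=-d}=h_-,$$
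*with either $\psi|_{z=0}=h$ or $v_3|_{z=0}=h_+$. There is a unique solution of zero $x$-mean with $v,\nabla\psi\in\mathcal A_\rho$. Omitting the unused datum,*
$$
\|v\|_\rho+\|\nabla\psi\|_\rho\le C\big(\|F\|_\rho+\|G\|_\rho+\|h_-\|_\rho+\|\nabla h\|_\rho+\|h_+\|_\rho\big). \tag{3.3}
$$

*Proof.* Replacing $v$ by $v-G$, we may assume $G=0$. Fix a mode $k$ with $k_1\ne0$. Since $(S_k^{-1})_{33}\neq0$ near $I$, the equations are equivalent to a linear system of ODEs for $\mathbf w=(|k|\psi,v_3)$. On a fixed complex neighbourhood of $I$,
$$|\mathbf w'|\le C_0|k|(|\mathbf w|+|F|),\qquad |v|+|\nabla\psi|\le C(|\mathbf w|+|F|).$$

Let $N=\sup_I|F|+|h_-|+|k||h|+|h_+|$ and $N'=\sup_I|\mathbf w|$. On $I$, positivity of $S_k$ gives
$$\operatorname{Re}(v_3\bar\psi)'=\operatorname{Re}\,v\cdot\overline{\nabla\psi}\ge c_0|\mathbf w|^2-CN^2,\qquad |v_3\psi|\le|\mathbf w|^2/|k| .$$
For $z_0\in I$, multiply by $\varrho=e^{-c_0|k||z-z_0|/2}$ and integrate by parts. This yields
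$$|k|\int_I\varrho|\mathbf w|^2\le C(N^2+NN').$$
Gronwall's inequality on an interval of length $\min(d,1)/|k|$ containing $z_0$ now gives $|\mathbf w(z_0)|^2\le C(N^2+NN')$. Hence $N'\le CN$.

This proves uniqueness, and therefore existence when $d<\infty$. When $d=\infty$, existence follows by variation of constants with $e^{\pm Kz}$.

Finally take $\Lambda\ge2C_0$, and so large that $D_1$ lies in the above neighbourhood. For $z\in D_\rho$, apply Gronwall's inequality along the segment from the nearest point of $I$. It gives
$$e^{\rho(z)|k|}|\mathbf w(z)|\le e^{\rho|k|}N'+\sup_{D_\rho}e^{\rho(\cdot)|k|}|F|.$$
Sum over $k$. ∎

Let $\chi=1+z/d$, or $\chi=e^z$ if $d=\infty$. Given $m=m(y)$, write $\zeta=\partial_x^{-1}v+m\chi\mathbf e_3$ and consider
$$
\begin{gathered}
\Pi\big(Sv+P\zeta+r\langle s\cdot\zeta\rangle\big)-\nabla\psi=F,\\
\operatorname{div}\big(v+\Pi(n\cdot\zeta)\mathbf e_1-G\big)=0,\qquad v_3|_{z=-d}=h_-,
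\end{gathered} \tag{3.4}
$$
with either top condition. Unique solvability with the bound (3.3), with $\|m\|_\rho$ added on the right, persists under small changes of the coefficients in $\mathcal A_\rho$. Indeed, one moves the changes into $F$ and $G$ and sums a Neumann series.

We call $\mathcal G$ *symmetric data* if it has the parities of $\mathcal F$ and $\langle\mathcal G_1\rangle=0$. For such data take
$$F=\mathcal G_1,\qquad G=\mathbf e_1\partial_x^{-1}\mathcal G_2,\qquad h_-=0. \tag{3.5}$$
A symmetric solution of (3.4) then satisfies $\dot{\mathcal F}_1=\mathcal G_1$, $\dot{\mathcal F}_2=\mathcal G_2$ and the bottom condition. The projection $\Pi$ loses nothing, because $\langle\dot{\mathcal F}_1\rangle=0$.

### Newton's method

In the next lemma, unknowns and data lie in their symmetry classes, and $\mathbf p$ lies in a complex Banach space.

**Lemma 3.2.** *Suppose that, uniformly for $\frac12\le\rho\le1$, the map $\mathcal F(W;\mathbf p)\in\mathcal A_\rho$ is bounded and holomorphic on $\|W-W^0\|_{\rho,5}<\delta$, $\|\mathbf p-\mathbf p_0\|<\delta$. Suppose that it commutes with complex conjugation and that $\mathcal F(W^0;\mathbf p_0)=0$. Assume there are linear maps $\mathcal R$, holomorphic in $(W,\mathbf p)$, such that for $0<\rho'<\rho$*
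$$
\|\mathcal R\mathcal G\|_{\rho',5}\le\frac{C\|\mathcal G\|_\rho}{(\rho-\rho')^N},\qquad
\|D\mathcal F\,\mathcal R\mathcal G-\mathcal G\|_{\rho'}\le\frac{C\|\mathcal F\|_\rho\|\mathcal G\|_\rho}{(\rho-\rho')^N}. \tag{3.6}
$$
*Let $W_0(\mathbf p)\in\mathcal A_{1,5}$ be holomorphic and real for real $\mathbf p$, with $W_0(\mathbf p_0)=W^0$. Then near $\mathbf p_0$ there is a holomorphic solution $W(\mathbf p)\in\mathcal A_{1/2,5}$ of $\mathcal F=0$. It is real for real $\mathbf p$, and*
$$\|W-W_0\|_{1/2,5}\le C\|\mathcal F(W_0;\mathbf p)\|_1 .$$

*Proof.* Average $\mathcal R(W;\mathbf p)\mathcal G$ with $\overline{\mathcal R(\bar W;\bar{\mathbf p})\bar{\mathcal G}}$. This preserves the hypotheses and makes $\mathcal R$ real.

Put $\rho_j=\frac12+2^{-j-1}$, $W_{j+1}=W_j-\mathcal R(W_j)\mathcal F(W_j)$ and $\delta_j=\|\mathcal F(W_j)\|_{\rho_j}$. While the iterates stay within $\delta/2$ of $W^0$, (3.6) and Taylor's formula give
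$$\|W_{j+1}-W_j\|_{\rho_{j+1},5}\le C_1^{j+1}\delta_j,\qquad\delta_{j+1}\le C_1^{j+1}\delta_j^2 .$$
Hence $C_1^{j+2}\delta_j\le(C_1^2\delta_0)^{2^j}$. For $\mathbf p$ near $\mathbf p_0$, the iterates therefore stay in that ball and converge uniformly. Each is holomorphic in $\mathbf p$, so the limit is too. ∎

## 4. Arithmetic

**Lemma 4.1.** *If $d=\infty$ and $\kappa/K_*=j/q$, with $q$ an odd prime and $0<j<q$, then $(\kappa,d)$ is admissible. The admissible pairs with $d<\infty$ are dense in $(0,\infty)^2$.*

*Proof.* Let $d=\infty$. Then $\nu=\kappa/K_*$, so (A3) holds. Also $qg_0^2/2=(q^2-j^2)/(2q)\notin\mathbb Z$.

If $\mathcal D(k)=0$, then $l=jk_2/k_1$ satisfies $l^2=q^2(k_1^2-1)+j^2$, so $l$ is an integer. If $k_1=1$, then $k_2=1$. If $k_1\ge2$, then $l>j$ and $q^2$ divides one of $l\pm j$. Hence $l\ge q^2-j$, and
$$q^2-j^2=(qk_1-l)(qk_1+l)>l\ge q^2-j,$$
a contradiction.

In finite depth $\partial_d\nu\ne0$, so the curves on which $\nu$ is a rational constant are dense. Such a curve is given by
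$$d=K_*^{-1}\operatorname{artanh}\big(\kappa/(\nu K_*)\big),\qquad g_0=\nu/\kappa,$$
with $\kappa$ in an interval starting at $0$. Each of the countably many remaining conditions excludes the zeros of an analytic function of $\kappa$. It suffices to show that none of these functions vanishes identically.

For (A1) this is clear. For (A3), note that $\kappa\partial_\kappa\log\nu\ge1-2\kappa^2/K_*^2>0$ when $\kappa<1$.

For (A2), first let $k_2\le k_1$ and $k\ne(1,1)$. Then
$$K\tanh (Kd)\le k_1K_*\tanh(k_1K_*d)\le k_1^2/g_0,$$
and one of the inequalities is strict.

Now let $k_2>k_1$. If $\mathcal D(k)\equiv0$, then $\nu K\sinh (Kd)\equiv k_1^2\kappa\cosh (Kd)$. Both sides are entire in $K^2$ and $d$, and $d(\kappa)$ is holomorphic near the segment $[0,ik_1/k_2]$. At $\kappa=ik_1/k_2$ we have $K=0$, and the identity fails. ∎

For $k_1\ge1$ and $k_2\ge0$ put $w_k=1+|\nu k_2-k_1^2|$.

**Lemma 4.2.** *For an admissible pair, $C^{-1}w_k\le|\mathcal D(k)|\le Cw_k$ whenever $k\ne(1,1)$.*

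*Proof.* Let $j=\nu k_2-k_1^2\in q^{-1}\mathbb Z$. As $|k|\to\infty$,
$$
\mathcal D(k)=j+\frac{g_0k_1^2}{K+\kappa k_2}+o(1)=j\,(1+o(1))+\frac{g_0^2\kappa k_2}{K+\kappa k_2}+o(1).
$$
Every sequence with $|k|\to\infty$ has a subsequence on which either $|j|\to\infty$ or $j$ is constant. In the first case $|\mathcal D|/w_k\to1$. In the second, $\mathcal D\to j+g_0^2/2$, which is nonzero by (A1). Now use (A2). ∎

## 5. The surface operator for pure gravity waves

Let $(\kappa,d)$ be admissible. In this section we treat the coefficients in (3.4) as independent. We assume that $S$ is a symmetric matrix, $n$ is independent of $z$, $\|s\|_{\rho,3}$ is bounded, and
$$\mathbf c=(S-S^0,P,n,r)$$
lies in a small fixed complex ball in $\mathcal A_{\rho,3}$. We also assume the parities that hold in §2:
$$
S\circ R_j=R_jSR_j,\qquad P\circ R_j=(-1)^jR_jPR_j,
$$
$$
n\circ R_j=R_jn,\qquad s\circ R_j=R_js,\qquad r\circ R_j=(-1)^jR_jr .
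$$
By Lemma 3.1, problem (3.4) is uniquely solvable. With $A=S^{-1}|_{z=0}$, define
$$B=\nu^{-1}\sqrt{A_{22}A_{33}-A_{23}^2}. \tag{5.1}$$
We want to solve (3.4) together with the condition $\zeta_3+B\psi_x=\mathcal G_3$ at $z=0$.

For $h(x,y)$ of zero $x$-mean, solve (3.4) with $\psi|_{z=0}=h$, $m=-\langle Bh_x\rangle$ and all other data zero. Set
$$Lh=v_3|_{z=0}+\partial_x(Bh_x).$$
The operator $L$ commutes with both reflections. At $\mathbf c=0$ it is the Fourier multiplier $L^0=\mathcal D(k)/g_0$.

**Lemma 5.1.** *There is a function $Q(x,y)\in\mathcal A_{\rho,2}$, bounded and holomorphic in $\mathbf c$ and equal to $1$ at $\mathbf c=0$, such that*
$$\|L\Pi(Qe_k)\|_\rho\le Cw_ke^{\rho|k|}\qquad(k_1\ge1,\ k_2\ge0).$$

*Proof.* We write $\mathcal O(\vartheta)$ for a function of norm at most $C\vartheta e^{\rho|k|}$. The definition of $w_k$ gives
$$
\frac K{k_1^2}\le Cw_k,\qquad \frac{k_1^2}{k_2}\le Cw_k\ \text{ if }k_2\ge k_1,\qquad K\le Cw_k\ \text{ if }k_2<k_1. \tag{5.2}
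$$

*Step 1: the symbol.* For complex $|t|\le1$ put
$$A_t=(\mathrm{Id}+t\,\mathbf e_1n^T)(S+tP)^{-1}\big|_{z=0}.$$
For $k\in\mathbb R^2\setminus\{0\}$, let $\theta=(ik_1,ik_2,\lambda)$, where $\lambda$ is the root near $K$ of $\theta\cdot A_t\theta=0$. Put $N(k,t)=(A_t\theta)_3$.

The quadratic formula and the binomial series show that $\lambda$ and $N$ are smooth functions of $(k,t)$ with values in $\mathcal A_{\rho,3}$. They are homogeneous of degree one in $k$, with bounds uniform in $\mathbf c$. Moreover $\|\lambda/K-1\|_\rho\le1/8$.

At $(k,t)=((0,1),0)$ we have $N=iA_{23}+A_{33}\lambda$. Hence $N^2=A_{22}A_{33}-A_{23}^2$, that is, $N=\nu B$. Let $N_1,N_2$ be the derivatives of $N$ in $k_1$ and in $t$ at that point. The parities show that $N$ is invariant under $(x,k_1,t)\mapsto(-x,-k_1,-t)$. Thus $N_1$ and $N_2$ are odd in $x$.

From now on $t=1/(ik_1)$. For $k_2\ge k_1$, homogeneity and Taylor's formula give
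$$\|N-\nu Bk_2-k_1N_1-k_2tN_2\|_\rho\le C\Big(\frac{k_1^2}{k_2}+\frac{k_2}{k_1^2}\Big)\le Cw_k.$$
Also $|k_2t+ik_1/\nu|\le Cw_k$. With $N_*=-iN_1-N_2/\nu$, we obtain
$$\|N-\nu Bk_2-ik_1N_*\|_\rho\le Cw_k. \tag{5.3}$$
For $k_2<k_1$, (5.3) follows directly from (5.2).

The function $(B_x+N_*)/B$ is odd in $x$, so we may define
$$Q=\exp\Big(-\partial_x^{-1}\frac{B_x+N_*}{2B}\Big).$$

*Step 2: an approximate solution.* Put
$$\psi^a=Qe^{z\lambda}e_k,\qquad v^a=(S+tP)^{-1}|_{z=0}\,\theta\,\psi^a.$$
Write $v^a=e^{ik_1x}\tilde v$. By (3.2), $e^{ik_1x}\partial_x^j\tilde v=\mathcal O(K)$ for $j\le2$. The identity
$$v^a=\partial_x\big(e^{ik_1x}(t\tilde v-t^2\tilde v_x)\big)+t^2e^{ik_1x}\tilde v_{xx}$$
and (5.2) give
$$\Pi v^a=v^a+\mathcal O(w_k),\qquad\zeta^a:=\partial_x^{-1}\Pi v^a=tv^a+\mathcal O(w_k).$$
The same identity, applied to $s\cdot v^a$, gives $\langle s\cdot\zeta^a\rangle=\mathcal O(w_k)$.

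We claim that $(\Pi v^a,\Pi\psi^a)$ solves (3.4) with $m=0$ and with $F,G,h_-=\mathcal O(w_k)$.

- By (3.1) and (3.2), both $(S+tP)v^a$ and $\nabla\psi^a$ equal $\theta\psi^a+\mathcal O(1)$. This bounds $F$.
- The field under the divergence is $\Pi(A_t\theta\psi^a)+\mathcal O(w_k)$. Since $\theta\cdot A_t\theta=0$,
$$\operatorname{div}(A_t\theta\psi^a)=(c_0+c_1z\lambda)e^{z\lambda}e_k,$$
where $c_0,c_1$ are independent of $z$ and have norm at most $CK$. This is the $z$-derivative of $\lambda^{-1}(c_0-c_1+c_1z\lambda)e^{z\lambda}e_k=\mathcal O(1)$. This bounds $G$.
- Finally, $zv^a=\mathcal O(1)$ by (3.2). Its trace at $z=-d$ bounds $h_-$.

*Step 3: conclusion.* The exact solution with $h=\Pi(Qe_k)$ has the same top value as $\Pi\psi^a$, and has $m=\langle B_xQe_k\rangle=\mathcal O(1)$. The bound for (3.4) gives $v=v^a+\mathcal O(w_k)$. Since $v_3^a|_{z=0}=NQe_k$, (5.3) yields
$$
L\Pi(Qe_k)=\Big[BQ(\nu k_2-k_1^2)+ik_1\big(2BQ_x+(B_x+N_*)Q\big)\Big]e_k+\mathcal O(w_k).
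$$
The second term in the bracket vanishes by the choice of $Q$. The first contributes $\mathcal O(w_k)$. ∎

**Proposition 5.2.** *Let $\|\mathbf c\|_{\rho,3}$ be sufficiently small. For symmetric data $\mathcal G\in\mathcal A_{\rho,1}$, there are a symmetric solution of (3.4)–(3.5), with some $m$, and a number $\gamma$ such that*
$$\zeta_3+B\psi_x=\mathcal G_3+\gamma\cos x\cos y\qquad\text{at }z=0. \tag{5.4}$$
*They are linear in $\mathcal G$ and holomorphic in the coefficients, and*
$$\|\zeta\|_{\rho'}+\|\psi\|_{\rho'}+|\gamma|\le C(\rho-\rho')^{-1}\|\mathcal G\|_{\rho,1}.$$
*For $\mathcal G=(0,0,\cos x\cos y)$ we have $\gamma=-1$.*

*Proof.* Let $\mathsf s_k=\sin k_1x\cos k_2y$ for $k_1\ge1$, $k_2\ge0$. Let $\mathcal B_\rho$ be their closed span in $\mathcal A_\rho$. Its norm is $\|\sum h_k\mathsf s_k\|_\rho=\sum|h_k|e^{\rho|k|}$. Let $\mathcal B^w_\rho$ be the space with the extra weight $w_k$.

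Let $\operatorname{Sym}$ be the projection onto functions odd in $x$ and even in $y$. Define a bounded operator on $\mathcal B_\rho$ by
$$\mathcal Q\mathsf s_k=\operatorname{Sym}(-iQe_k).$$
It is the identity at $\mathbf c=0$.

Since these are weighted $\ell^1$ spaces, Lemma 5.1 shows that $L\mathcal Q$ extends from finite sums to a bounded operator $\mathcal B^w_\rho\to\mathcal B_\rho$. The bound is uniform on a fixed complex ball of coefficients. The extension agrees with the composition $L\mathcal Q$, which is continuous into every $\mathcal B_{\rho'}$ with $\rho'<\rho$.

This operator is holomorphic in the coefficients on each basis vector. Being uniformly bounded, it is holomorphic in operator norm. The Schwarz lemma therefore gives
$$\|L\mathcal Q-L^0\|_{\mathcal B^w_\rho\to\mathcal B_\rho}\le C\|\mathbf c\|_{\rho,3}.$$
By Lemma 4.2 and a Neumann series, the map $(h,\gamma)\mapsto L\mathcal Qh+\gamma\mathsf s_{(1,1)}$ is an isomorphism from $\{h\in\mathcal B_\rho^w:h_{(1,1)}=0\}\times\mathbb C$ onto $\mathcal B_\rho$. Its inverse is uniformly bounded.

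Now solve (3.4)–(3.5) with $\psi|_{z=0}=0$ and $m=\langle\mathcal G_3\rangle$, and call the result $(v^1,\psi^1)$. Next solve
$$L\mathcal Qh+\gamma\mathsf s_{(1,1)}=\partial_x\mathcal G_3-v_3^1|_{z=0}.$$
Add to $(v^1,\psi^1)$ the solution that defines $L\mathcal Qh$. The sum satisfies both the $x$-mean and the $x$-derivative of (5.4). The bound follows from $\|\nabla\mathcal Qh\|_{\rho'}\le C(\rho-\rho')^{-1}\|h\|_\rho$.

For the special data, $h=0$ and $\gamma=-1$ solve the last equation. ∎

By uniqueness at each step, the constructions for different radii agree.

## 6. Proofs of Theorems 1 and 2

Let $\sigma=0$. The unknown is $W=(Y,\phi,\alpha,\beta,g,\ell)$. The parameter is $\mathbf p=(\varepsilon,f,\tau)$, near $\mathbf p_0=(0,1,1)$. We normalise $\Phi(0)=0$.

For the matrix $S$ of §2 we have $A_{22}A_{33}-A_{23}^2=S_{11}/\det S$, so $B=\kappa|X_x|/(\nu\omega)$. We add a fourth equation:
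$$
\mathcal F_4:=\log\frac{a_xB\,\mathfrak t_3}{\omega J}=\log\frac{\kappa\,a_x|X_x|\,\mathfrak t_3}{\nu\,\omega^2J}=0\qquad\text{at }z=0. \tag{6.1}
$$

For $\mu=(g,\ell)$, let $W^\mu$ consist of $\mu$, $\alpha=\beta=0$, and the linear wave (2.3) with $U=1$ and $k=(1,1)$. Let $g_\ell$ be the value of $g_0$ at $\kappa=1/\ell$. Then
$$
\mathcal F(W^\mu;\mathbf p_0)=(0,0,\Delta_1\cos x\cos y,\Delta_2),\qquad \Delta_1=g-g_\ell,\quad\Delta_2=\log\frac g{\nu\ell}.
$$
The map $\Delta$ vanishes at $\mu_0=(g_0,1/\kappa)$, and $D\Delta(\mu_0)$ is invertible by (A3).

Put $W^0=W^{\mu_0}$. Let $E^0$ be its function $E$, and fix $E_*>2\|E^0\|_{1,4}$. By the algebra property, $\mathcal F$ and the coefficients of (2.2) are bounded and holomorphic near $(W^0,\mathbf p_0)$ as maps from $\mathcal A_{\rho,5}$ to $\mathcal A_{\rho,3}$. Within distance $\delta$ of that point, $\|\mathbf c\|_{\rho,3}\le C\delta$.

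### The approximate inverse

We verify (3.6). Call an error *quadratic* if it obeys the second bound in (3.6).

*Step 1: the first three equations.* Apply Proposition 5.2, at a slightly smaller radius, to
$$\Big(\mathcal G_1,\ \mathcal G_2,\ \frac J{\mathfrak t_3}\big(\mathcal G_3-\frac\omega{a_x}\mathcal G_{1,1}\big)\Big).$$
This gives a number $\gamma(\mathcal G)$ and a variation $\mathcal R_1\mathcal G$ of $(Y,\phi)$. If $\gamma(\mathcal G)=0$, then by (2.2) this variation solves the first two linearised equations exactly. It solves the third with error
$$J^{-1}(\mathfrak t_1\zeta_1+\mathfrak t_2\zeta_2)+(1-e^{\mathcal F_4})\,\omega T\psi .$$
This error is quadratic, by (2.1) and the identity $p|_{z=0}=-\varepsilon\mathcal F_3$.

*Step 2: two scalar conditions.* Let $\mathcal V=D_\mu W^\mu|_{\mu_0}$, and put
$$\dot W^1=\mathcal V\dot\mu+\mathcal R_1(\mathcal G-D\mathcal F\,\mathcal V\dot\mu),\qquad \mathcal G_*=\mathcal G_4-D\mathcal F_4\dot W^1 .$$
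We choose $\dot\mu\in\mathbb C^2$ so that $\gamma(\mathcal G-D\mathcal F\,\mathcal V\dot\mu)=0$ and $\mathcal G_*$ has zero mean over $\mathbb T^2$. To see that this is possible, note that
$$D\mathcal F\,\mathcal V\dot\mu=\big(0,0,(D\Delta_1\dot\mu)\cos x\cos y,\ D\Delta_2\dot\mu\big)+O(\delta|\dot\mu|).$$
The derivative of $\mathcal F_4$ in $(Y,\phi)$ is $O(\delta)$, because it vanishes at $\mathbf p_0$. Also $J/\mathfrak t_3=1/g_0+O(\delta)$.

Hence, up to signs, the two conditions form a linear system with matrix $(g_0^{-1}D\Delta_1,D\Delta_2)+O(\delta)$. These scalar estimates use only a fixed loss of radius, since $\rho\ge\frac12$. For small $\delta$ we obtain a unique $\dot\mu$, and $|\dot\mu|\le C\|\mathcal G\|_\rho$.

*Step 3: relabelling.* Compose $Y,\phi,a,b$ with a change of labels $\Psi=(\Psi_1(x,y),\Psi_2(y),z)$. Then $E,\omega,u,p,\mathfrak t_3$ transform as scalars. The functions $a_x$ and $|X_x|$ gain a factor $\partial_x\Psi_1$, and $J$ gains a factor $\Psi_2'$.

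Let $\xi=(\xi_1(x,y),\xi_2(y),0)$, and put
$$\dot W^2=(\xi\cdot\nabla Y,\ \xi\cdot\nabla\phi,\ \xi\cdot\nabla a,\ \xi\cdot\nabla b,\ 0,\ 0).$$
Differentiating the transformation rules gives
$$
\begin{aligned}
D\mathcal F_1\dot W^2&=\xi\cdot\nabla\mathcal F_1+(D\xi)^T\mathcal F_1,& D\mathcal F_2\dot W^2&=\operatorname{div}(\xi\mathcal F_2),\\
D\mathcal F_3\dot W^2&=\xi\cdot\nabla\mathcal F_3,& D\mathcal F_4\dot W^2&=\xi\cdot\nabla\mathcal F_4+2\partial_x\xi_1-\xi_2' .
\end{aligned}
$$
By linearity these identities also hold for complex $\xi$. Choose
$$\xi_1=\tfrac12\partial_x^{-1}\Pi\mathcal G_*,\qquad \xi_2=-\partial_y^{-1}\langle\mathcal G_*\rangle.$$
Then $\dot W^2$ has the required symmetries, and $D\mathcal F\dot W^2=(0,0,0,\mathcal G_*)$ up to a quadratic error.

Thus $\mathcal R\mathcal G=\dot W^1+\dot W^2$ satisfies (3.6), by Cauchy's estimates. Every step is holomorphic in $(W,\mathbf p)$.

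### Proof of Theorem 1

Apply Lemma 3.2 with $W_0=W^0$, and take $\tau=1$. By §2, real parameters give analytic waves with the stated dependence and asymptotics.

If $d=\infty$, consider the closed ideal of functions whose Fourier coefficients tend to zero as $z\to-\infty$. It contains $\chi$. It is preserved by differentiation and by the solution operator of Lemma 3.1. It contains $\mathcal F_1,\mathcal F_2$ whenever it contains $Y,\phi$. Hence $Y$ and $\phi$ stay in this ideal throughout the iteration, and $\mathbf u\to f(0)\mathbf e_1$.

The function $E$ is close to
$$E^0=\tfrac12\big[(\cos^2y+\kappa^2\sin^2y)Z_{K_*}^2+(Z_{K_*}')^2\cos^2y\big].$$
This function is positive, strictly increasing in $z$, and depends on $y$. So $E$ is non-constant, and $\Gamma=(1+\varepsilon^2E)f(E)$ is constant only in the stated case. ∎

The special cases follow directly.

- In (a), $\Gamma=1$.
- For (b), define $\Gamma_h$ by $\Gamma_h(1)=1$ and $\Gamma_h'(\omega)=-2\pi\omega^{-3}h'(2\pi/\omega)$. Since $\Gamma_h'(1)\ne1$, the equation $\Gamma_h(\omega)=\omega(1+\varepsilon^2E)$ defines $\omega=f_\varepsilon(E)$ near $1$. Then $dH=\omega\,d\Gamma=d\big(h(2\pi/\omega)\big)$.
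- In (c), $X-t\mathbf e_1$ is periodic in time $t$ along each particle path.
- In (d), the flow at $\varepsilon=0$ is $f(E)\mathbf e_1$.

### Proof of Theorem 2

Take $\varepsilon=0$, $\tau=1$ and $f=1+t\varphi$, where $\varphi$ is a real polynomial. We claim that $\partial_t\ell|_{t=0}\ne0$ for some $\varphi$.

Equation (6.1) reads $ga_x^2=\nu\ell b'\omega^2$ at $z=0$. Hence $a=x$, and
$$\frac g{\nu\ell}=\frac1{2\pi}\int_0^{2\pi}\omega^2|_{z=0}\,db. \tag{6.2}$$

Use $b$ as the second label, and put $M_0=\operatorname{diag}(1,\ell,1)$. The other equations imply
$$\omega^2M_0Y_{xx}=\nabla(\omega^2\partial_xY_1),\qquad\partial_x\operatorname{div}(M_0^{-1}Y)=0,\qquad(\omega^2\partial_xY_1+gY_3)|_{z=0}=0 .$$
Let $Y^\ell=M_0^{-1}\nabla\Theta$ be the linear wave in $W^\mu$. Test the first equation against the divergence-free field $M_0^{-1}Y^\ell$. Separately, integrate $M_0^{-1}Y\cdot\nabla\Theta$ by parts. This gives
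$$\int\omega^2\,Y\cdot Y^\ell=g\int_{z=0}Y_3Y_3^\ell,\qquad\int Y\cdot Y^\ell=g_\ell\int_{z=0}Y_3Y_3^\ell. \tag{6.3}$$

Suppose $\partial_t\ell=0$ at $t=0$. Differentiate (6.2), and the quotient of the two identities in (6.3). Both compute $\partial_t\log g$, so
$$\frac1{2\pi}\int\varphi(E^0)|_{z=0}\,dy=\frac{\iint\varphi(E^0)E^0\,dy\,dz}{\iint E^0\,dy\,dz}.$$
If this held for all polynomials, it would hold for all continuous $\varphi$. It fails for $\varphi(E)=(\min_{z=0}E^0-E)_+$, since the left side is zero and the right side is positive. The claim follows.

By the implicit function theorem, for every $(\ell_*,\tau)$ near $(1/\kappa,1)$ we can solve $\ell=\ell_*$ for an analytic function $t=t(\varepsilon)$. For $\varepsilon\ne0$ the polynomial $(1+\varepsilon^2E)(1+t\varphi(E))$ is non-constant, so these waves are rotational.

We thus have branches for all period ratios and depths near any admissible pair. Lemma 4.1 gives density. Rescaling lengths and velocities gives the prescribed $d$ and $g$. ∎

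## 7. Proof of Theorem 3

Here $\alpha=\beta=0$, $\tau=1$ and $\ell=1/\kappa$. The number $g$ is fixed, and (6.1) is not imposed.

### Step 1: two resonant modes

The function $\mathsf n$ in (2.4) satisfies
$$
\frac1{\mathsf n(K)}=\min_{\varphi(0)=1}\int_IU^{-2}(\varphi'^2+K^2\varphi^2),\qquad
K^2\mathsf n(K)=\min_{\substack{\varphi(0)=1\\\varphi(-d)=0}}\int_IU^2(\varphi'^2+K^2\varphi^2). \tag{7.1}
$$
The minimisers are $Z_K/Z_K(0)$ and $U^{-2}Z_K'$.

By the second formula, $g+\sigma K^2-K^2\mathsf n(K)$ is convex in $K^2$ and tends to infinity. At $K=0$ it equals $g-(\int U^{-2})^{-1}<0$. So it has exactly one positive root $k_0$, and this root is simple.

The same formula shows that $k_0$ increases to infinity with $c$. Since $|V'|\le C(x_3+d)$, conditions (1.3) hold for large $c$, and they persist as $c$ increases.

Scale lengths so that $k_0=2$. By the first formula in (7.1), $\mathsf n$ is decreasing. Hence, for fixed $k_1$, $\mathsf m(k)$ has positive derivative in $K$. Since $\mathsf m(1,0)<0$, there is a unique $\kappa>0$ with $\mathsf m(1,1)=0$. Also $\mathsf m(k_1,0)>0$ for $k_1\ge3$. Thus the only zeros of $\mathsf m$ with $k_1\ge1$, $k_2\ge0$ are $(2,0)$ and $(1,1)$. Comparing these two equations shows that $K_*\ne2$.

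### Step 2: the law $f$

Let $(Y^0,\phi^0)$ be the linear wave (2.3) with $k=(2,0)$. With $Z=Z_2$, it has $E^0=2U^{-4}(4Z^2+Z'^2)$. Put $\upsilon=U'/U$ and $q=Z'/Z$. Then
$$q'=4+2\upsilon q-q^2,\qquad q(-d)=0,\qquad |\upsilon|\le\tanh2(z+d).$$
The function $\frac65\tanh2(z+d)$ is a subsolution, and the constant $\frac{10}3$ is a supersolution. Therefore
$$\tfrac65\tanh2(z+d)\le q\le\tfrac{10}3.$$
Differentiation gives
$$\frac{(E^0)'}{E^0}=\frac{16(q-\upsilon)}{4+q^2}.$$

It follows that $E^0$ is an analytic function of $(z+d)^2$ with positive derivative, including at the bed. Hence $U=f(E^0)$ with $f$ holomorphic near $E^0(I)$. Moreover,
$$
\vartheta:=\frac{4E^0f'(E^0)}{U}=\frac{\upsilon(4+q^2)}{4(q-\upsilon)},\qquad1+\vartheta=\frac{q(4+\upsilon q)}{4(q-\upsilon)}\ge\frac1{11}. \tag{7.2}
$$
For large $\Lambda$, the function $f(E)$ is defined for $E$ near $E^0$ in $\mathcal A_{\rho,j}$ by its Taylor series about $E^0(z)$. The same holds for $\Phi(E)$.

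### Step 3: linearisation at the planar wave

At $\varepsilon=0$ and $Y=Y^0$, the first equation in (3.4) is
$$US^0v-U'\zeta_1\mathbf e_3+2f'(E^0)\langle Y_x^0\cdot v\rangle(\nabla Y_1^0+Y_x^0)-\nabla\psi=F.$$
Apply the bounded invertible map $F\mapsto\tilde F=UF+U'\mathbf e_3\partial_x^{-1}F_1$. Since $U^2Y_x^0=\nabla(U^2Y_1^0)$, we obtain
$$U^2S^0v+4Uf'(E^0)\langle Y_x^0\cdot v\rangle Y_x^0-\nabla(U\psi)=\tilde F .$$

On symmetric fields, the operator acting on $v$ is a Fourier multiplier:
$$S_k=U^2S^0\quad(|k_1|\neq2),\qquad S_k=U^2(S^0+\vartheta\,\mathsf e\mathsf e^*)\quad(|k_1|=2).$$
Here, for real $z$, $\mathsf e\perp\mathbf e_2$ is the unit vector along the corresponding Fourier coefficient of $Y_x^0$. The matrices are holomorphic near $I$, and positive definite on $I$ by (7.2). So Lemma 3.1 applies with the unknown $U\psi$. Consequently (3.4) is uniquely solvable in the symmetric class, for these coefficients and all nearby ones.

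Given $h(x,y)$, even in both variables, impose $\zeta_3|_{z=0}=h$ by taking $m=\langle h\rangle$ and $v_3|_{z=0}=h_x$. At the planar wave, with the other data zero, the right side of the third line of (2.2) is a Fourier multiplier $\tilde{\mathsf m}(k)$ acting on $h$. For $k_1,k_2\ge0$ it equals
$$
\tilde{\mathsf m}(k)=
\begin{cases}
g+\sigma K^2,&k_1=0,\\
g+\sigma K^2-4\tilde{\mathsf n}(k),&k_1=2,\\
\mathsf m(k),&\text{otherwise.}
\end{cases}
$$
By Dirichlet's principle, with $\nabla\varphi=(ik\varphi,\varphi')$,
$$\frac1{\tilde{\mathsf n}(k)}=\min_{\varphi(0)=1}\int_I\overline{\nabla\varphi}\cdot S_k^{-1}\nabla\varphi .$$
Comparison with (7.1) gives $\tilde{\mathsf n}\le(1+\sup|\vartheta|)\,\mathsf n(2)$. Since $\mathsf m(2,0)=0$,
$$\tilde{\mathsf m}(2,k_2)\ge\sigma\kappa^2k_2^2-4\,\mathsf n(2)\sup|\vartheta|. \tag{7.3}$$

Let $c\to\infty$, in units where $k_0=2$ and $U(0)=1$. Then $d\to\infty$, $g\to0$, and $U\to1$ and $\upsilon/\tanh2(z+d)\to0$ uniformly. By (7.1), $K\mathsf n(K)\to1$ uniformly for $K\ge1$. Hence $\sigma\to\frac12$ and $K_*^3\to2$, while $\sup|\vartheta|\to0$ by (7.2). So for large $c$, the right side of (7.3) is positive for all $k_2\ge1$.

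Each $\tilde{\mathsf m}(2,k_2)$ is analytic in $c$ near $[c_*,\infty)$, because $k_0$ and $\kappa$ are simple roots. On a bounded interval of $c$, (7.3) shows that only finitely many of these functions can vanish. After discarding finitely many $c$, we therefore have
$$|\tilde{\mathsf m}(k)|\ge C^{-1}(1+|k|)^2\qquad\text{for }k_1,k_2\ge0,\quad k\ne(2,0),(1,1). \tag{7.4}$$
For large $k$ this uses $\mathsf n(K)\le C/K$.

### Step 4: solution with counterterms

Take $W=(Y,\phi,\gamma_1,\gamma_2)$ as the unknown, and replace $\mathcal F_3$ by
$$\mathcal F_3-\gamma_1\cos2x-\gamma_2\cos x\cos y .$$
Curvature is invariant under reparametrisation, so
$$D\mathcal K[X]\dot Y=J^{-1}(\zeta_1\mathcal K_x+\zeta_2\mathcal K_y)+\mathcal J\zeta_3.$$
Here $\mathcal J$ is a second-order operator in $(x,y)$. Its coefficients involve at most three derivatives of $X$, and it equals $-\partial_x^2-\kappa^2\partial_y^2$ at $\varepsilon=0$.

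Near the planar wave, the third line of (2.2) therefore defines an operator on $h$ that is close to $\tilde{\mathsf m}$ in the norm $\mathcal A_{\rho,2}\to\mathcal A_\rho$. Restrict $h$ to have no component along the two exceptional modes, and include $\dot\gamma_1,\dot\gamma_2$ as unknowns. By (7.4), the resulting operator is invertible. Together with (3.4)–(3.5), this gives an exact right inverse of $D\mathcal F$ satisfying (3.6).

Now let $U_t=U+t_1\varphi_1+t_2\varphi_2$, where $\varphi_1,\varphi_2$ are real polynomials in $(z+d)^2$, chosen below. For small complex $t$, Step 2 and the inverse function theorem give a law $f_t$, holomorphic in $t$. Let $\mathsf m_t$ be the symbol (2.4) for $U_t$.

Apply Lemma 3.2 with the law $f_t$ and parameters $(\varepsilon,\varsigma,t)$ near zero. As the starting point, take the $(2,0)$ linear wave on $U_t$ plus $\varsigma$ times the $(1,1)$ linear wave, with
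$$\gamma_1=\mathsf m_t(2,0),\qquad\gamma_2=\varsigma\,\mathsf m_t(1,1).$$
The two waves have different $x$-frequencies, so they produce no cross term in $E$. Hence the initial residual is $O(|\varepsilon|+|\varsigma|^2)$. The solution differs from the starting point by the same order.

When $\varsigma=0$, every iterate is independent of $y$ and has $\gamma_2=0$. So $\gamma_2/\varsigma$ is analytic, and
$$(\gamma_1,\gamma_2/\varsigma)=\big(\mathsf m_t(2,0),\ \mathsf m_t(1,1)\big)\qquad\text{at }\varepsilon=\varsigma=0. \tag{7.5}$$

### Step 5: removal of the counterterms

By (7.1), the derivative of $\mathsf m(k)$ with respect to $U$, in the direction $\varphi$, is a nonzero multiple of
$$\int_I\varphi\,U^{-3}\mathcal E_K,\qquad\mathcal E_K=K^2Z_K^2+(Z_K')^2 .$$
At the bed, $\mathcal E_K''/\mathcal E_K=4K^2$. Since $K_*\ne2$, the functions $\mathcal E_2$ and $\mathcal E_{K_*}$ are linearly independent. Polynomials in $(z+d)^2$ are dense in $C(I)$. We can therefore choose $\varphi_1,\varphi_2$ so that (7.5) has invertible $t$-derivative at $t=0$.

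The implicit function theorem gives an analytic $t(\varepsilon,\varsigma)$, with $t(0,0)=0$, for which $\gamma_1=\gamma_2=0$. By §2 we obtain a two-parameter analytic family of waves with fixed $g,\sigma,d$ and fixed periods. At $(0,0)$ it is the flow $U(x_3)\mathbf e_1$.

The function $\eta/\varepsilon$ is independent of $x_2$ when $\varsigma=0$. When $\varepsilon=0$ it equals
$$\cos2x_1+\varsigma\cos x_1\cos\kappa x_2+O(\varsigma^2).$$
Taking $\varsigma$ to be a suitable multiple of $\varepsilon$ and undoing the scaling proves Theorem 3. ∎
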